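\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\bfk{\mathbf{k}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\bbA{\mathbb{A}}
\def\Aut{{\sf{Aut}}}
\def\GL{{\sf{GL}}}
\def\SL{{\sf{SL}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\begin{document}

\title{On the Atiyah conjecture for $p$-valued groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

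\begin{abstract}
We prove the strong Atiyah conjecture over $\C$ for all $p$-valued groups, of finite or infinite rank, and its analogue modulo $p$. As a consequence, every finitely generated group of automorphisms of an algebraic variety in characteristic $0$ satisfies the weak Atiyah conjecture, and has a finite index subgroup that satisfies the strong one.
\end{abstract}

\maketitle

\section{Von Neumann ranks}\label{par:Intro}

Let $\Gamma$ be a group. A $k\times l$ matrix $A$ with entries in $\C[\Gamma]$ defines, by right multiplication, an operator $\ell^2(\Gamma)^k\to \ell^2(\Gamma)^l$. Its {\bf von Neumann rank} $\rk_\Gamma(A)$ is the von Neumann dimension of the closure of the image. This real number can be computed in any subgroup containing the support of $A$, and $L^2$-Betti numbers are integral combinations of such ranks (see \cite{Luck:book}).

The {\bf strong Atiyah conjecture} for a torsion free group $\Gamma$ asserts that
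\begin{equation}
\rk_\Gamma(A)\in \Z
\end{equation}
for every $A$. By \cite{Linnell}, this means that the division closure of $\C[\Gamma]$ in the algebra of affiliated operators is a division ring. If $\Gamma$ has torsion and its finite subgroups have bounded order, the conjecture allows the least common multiple of these orders as a denominator. The {\bf weak Atiyah conjecture} only asks for some common denominator.

Let $p$ be a prime. Following Lazard \cite{Lazard}, a group is {\bf $p$-valued} if it carries a function $\omega$ with values in $\left(\frac{1}{p-1},+\infty\right]$, infinite only at the identity, such that
\begin{equation}\label{eq:p-valuation}
\begin{gathered}
\omega(gh^{-1})\geq \min(\omega(g),\omega(h)), \qquad \omega([g,h])\geq \omega(g)+\omega(h),\\
\omega(g^p)=\omega(g)+1 .
\end{gathered}
\end{equation}
Here $[g,h]=g^{-1}h^{-1}gh$. Such a group is torsion free. The basic example, for $p$ odd, is a group of linear transformations that are congruent to the identity modulo $p$, on a free $\Z_p$-module of any rank.

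In finite rank, $p$-valued groups are subgroups of compact $p$-adic analytic groups. The strong Atiyah conjecture is then a theorem of Farkas and Linnell \cite{Farkas-Linnell} for algebraic coefficients, and of Jaikin-Zapirain \cite{Jaikin:base} for complex ones; see also \cite{Harris, BLLS}. It implies the weak conjecture for finitely generated linear groups in characteristic $0$. The proof uses that the Iwasawa algebra is Noetherian. By approximation, the result extends to groups that are residually torsion free compact $p$-adic analytic, and this is how Fisher and Ng \cite{Fisher-Ng} recently obtained the weak conjecture for mapping class groups and for outer automorphism groups of right-angled Artin groups. Other methods give the strong conjecture for locally indicable groups \cite{Jaikin-Lopez} and, in two recent preprints, for torsion free subgroups of hyperbolic groups \cite{BMM} and for certain iterated graphs of groups \cite{Mghirbi-Douglas}.

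We remove the assumption of finite rank, and we get the following results.
\begin{itemize}
\item Every $p$-valued group satisfies the strong Atiyah conjecture, and every finitely generated $p$-valued pro-$p$ group satisfies its analogue modulo $p$ (see Theorems A and B in \S~\ref{par:mod-p} and \S~\ref{par:complex}).
\item In characteristic $0$, every finitely generated group of automorphisms of an algebraic variety has a torsion free subgroup of finite index that satisfies the strong Atiyah conjecture. So does the automorphism group of every finitely generated linear group (see Theorem C and Corollary~\ref{cor:aut-linear} in \S~\ref{par:varieties}).
\end{itemize}
The second result is new already for polynomial automorphisms of $\C^3$, where approximation by analytic groups is impossible in general (see \S~\ref{par:example}).

\section{Coefficients of characteristic $p$}\label{par:mod-p}

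The problem is easier modulo $p$. We treat it first, and we develop along the way the tools that are common to both characteristics.

Let $G$ be a finitely generated pro-$p$ group, and let $A$ be a matrix over $\F_p[[G]]$. For an open normal subgroup $U$, divide by $[G:U]$ the $\F_p$-rank of the operator defined by $A$ over $\F_p[G/U]$. Along any decreasing chain of such subgroups with trivial intersection, these numbers converge to a limit $\rk_G(A)$ which does not depend on the chain (see \cite{Jaikin:survey}, Proposition~11.2). When a pro-$p$ group is said to be $p$-valued, the subgroups $G_\lambda=\{g\,;\ \omega(g)\geq \lambda\}$ are assumed to be open.

\begin{thmA}
Let $G$ be a finitely generated $p$-valued pro-$p$ group. Then $\rk_G(A)$ is an integer for every matrix $A$ over $\F_p[[G]]$.
\end{thmA}

This integrality was known for pro-$p$ groups that are residually torsion free analytic \cite{Jaikin-Shusterman}, or torsion free and virtually free-by-$\Z_p$ \cite{Jaikin-Souza}.

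\subsection{Lazard's coordinates}
The content of this paragraph is due to Lazard. We recall the arguments because most accounts assume finite rank.

\subsubsection{Ordered bases}\label{par:bases}
The minimum of $\omega$ is attained, hence is larger than $1/(p-1)$. Replace $\omega$ by $(\lfloor e\omega\rfloor-1)/e$ for a large integer $e$, and set $\eta=1/e$. The new function still satisfies \eqref{eq:p-valuation}, its finite values are in $\eta\Z$ and larger than $1/(p-1)$, and
\begin{equation}\label{eq:strict}
\omega([g,h])\geq \omega(g)+\omega(h)+\eta .
\end{equation}
We keep this normalization from now on.

For $\lambda\in\eta\Z$, the quotient $\gr_\lambda=G_\lambda/G_{\lambda+\eta}$ is a finite $\F_p$-vector space, central in $G/G_{\lambda+\eta}$. The $p$-th power induces an injective linear map $\gr_{\lambda-1}\to\gr_{\lambda}$ (see \cite{Lazard}, III.2.1, or \cite{Schneider}, \S~25). For each $\lambda$, lift to $G$ a basis of a complement of its image. This gives a finite or infinite list $g_1,g_2,\ldots$, and only finitely many of the numbers $\omega_i=\omega(g_i)$ lie below any given bound. The elements $g_i^{p^a}$ with $a\geq 0$ and $\omega_i+a=\lambda$ form a basis of $\gr_\lambda$.

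Fix an integer $m\geq 1$. Set $q_i=p^{a_i}$, where $a_i$ is the least integer $\geq 0$ such that $\omega_i+a_i\geq m$. Almost all the $q_i$ are equal to $1$, and
\begin{equation}
N_m:=[G:G_m]=\prod_i q_i .
\end{equation}
By induction on $\lambda$, every coset of $G_m$ contains an ordered product $g^\alpha=g_1^{\alpha_1}g_2^{\alpha_2}\cdots$ with $0\leq \alpha_i<q_i$; by counting, it contains only one. Letting $m$ grow, we see that $\alpha\mapsto g^\alpha$ is a homeomorphism from $\prod_i\Z_p$ to $G$. The same argument applies to the group $G_m$ and the elements $h_i=g_i^{q_i}$.

\subsubsection{The Iwasawa algebra}
Let $K$ be a finite extension of $\Q_p$, with valuation ring $\OO$, uniformizer $\pi$ and residue field $\kappa$. Its valuation $v$ is normalized by $v(p)=1$. Set $b_i=g_i-1$. For a finitely supported sequence $\alpha$ of non-negative integers, write
\begin{equation}
b^\alpha=b_1^{\alpha_1}b_2^{\alpha_2}\cdots, \qquad |\alpha|=\sum_i\alpha_i\omega_i .
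\end{equation}
There are finitely many $\alpha$ with $|\alpha|$ below any given bound. By the above homeomorphism and the isomorphism $\OO[[\Z_p]]\simeq\OO[[T]]$, the elements of $\OO[[G]]$ are exactly the series $\sum_\alpha c_\alpha b^\alpha$ with $c_\alpha\in\OO$. The coefficients are unique, and the profinite topology is that of coefficientwise convergence. The same holds for $\F_p[[G]]$.

\begin{lem}\label{lem:Lazard}
In $\Z_p[[G]]$, let $J_\lambda$ be the set of series $\sum c_\gamma b^\gamma$ such that $v(c_\gamma)+|\gamma|\geq\lambda$ for all $\gamma$. Then $g-1\in J_{\omega(g)}$ for every $g\neq 1$, and
\[
b^\alpha b^\beta-b^{\alpha+\beta}\in J_{|\alpha|+|\beta|+\eta}.
\]
\end{lem}

\begin{proof}
For $\lambda\in\eta\Z$, let $I_\lambda$ be the closed span of the products $p^j(x_1-1)\cdots(x_n-1)$ with $x_i\in G$ and $j+\sum\omega(x_i)\geq\lambda$. Then $J_\lambda\subset I_\lambda$ and $I_\lambda I_\mu\subset I_{\lambda+\mu}$. The image of $I_\lambda$ in $(\Z/p^a\Z)[G/G_m]$ vanishes for $\lambda$ large, since the augmentation ideal of this ring is nilpotent. Consider the identities
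\begin{align*}
xy-yx&=yx([x,y]-1),\\
xy-1&=(x-1)+(y-1)+(x-1)(y-1),\\
x^p-1&=p(x-1)+\tbinom{p}{2}(x-1)^2+\cdots+(x-1)^p .
\end{align*}
The first one and \eqref{eq:strict} show that the ring $\bigoplus_\lambda I_\lambda/I_{\lambda+\eta}$ is commutative. The other two and the inequality $p\,\omega(x)>\omega(x)+1$ show that it is generated by the classes of $p$ and of the $b_i$. Hence $I_\lambda\subset J_\lambda+I_{\lambda+\eta}$. Iterating, and using that $J_\lambda$ is closed, we get $I_\lambda=J_\lambda$. Both assertions follow.
\end{proof}

\subsection{Valuations and symbols}\label{par:valuations}
A {\bf valuation} on a ring is a function $w$ with values in $\R\cup\{+\infty\}$, infinite only at $0$, such that $w(aa')=w(a)+w(a')$ and $w(a+a')\geq\min(w(a),w(a'))$. We attach to each non-zero series $a=\sum c_\alpha b^\alpha$ a number $w(a)$ and a {\bf symbol} $\sigma(a)$, which is a polynomial in commuting variables $X_1,X_2,\ldots$ over $\kappa$. There are two cases.
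\begin{enumerate}
\item[(i)] The ring is $R=\F_p[[G]]$; we set $\kappa=\F_p$ and $s=1$. Then $w(a)$ is the minimum of $|\alpha|$ for $c_\alpha\neq 0$, and $\sigma(a)$ is the sum of the $c_\alpha X^\alpha$ over the indices that realize this minimum.
\item[(ii)] The ring is $R=\OO[[G]][1/p]$, and $s\in(0,1)$ is a parameter. Then $w=v_s$, where
\begin{equation}\label{eq:vs}
v_s(a)=\min_\alpha\,(v(c_\alpha)+s|\alpha|).
\end{equation}
Write $c_\alpha$ as a power of $\pi$ times a unit $u_\alpha$, with residue $\bar u_\alpha\in\kappa$. The symbol $\sigma(a)$ is the sum of the $\bar u_\alpha X^\alpha$ over the indices that realize the minimum.
\end{enumerate}
In finite rank, the functions $p^{-v_s}$ are the norms of Schneider and Teitelbaum \cite{Schneider-Teitelbaum}.

In both cases, the image of $J_\lambda$ in $R$ satisfies $w\geq s\lambda$, and the condition $w\geq\lambda$ is closed in $\F_p[[G]]$ and in $\OO[[G]]$. Denote by $a*a'$ the product of two series computed as if the $b_i$ commuted. Lemma~\ref{lem:Lazard} gives $w(aa'-a*a')\geq w(a)+w(a')+s\eta$. Therefore $w$ is a valuation, $\sigma$ is multiplicative, and
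\begin{equation}\label{eq:almost-commutative}
w(aa'-a'a)\geq w(a)+w(a')+s\eta, \qquad w(g-1)\geq s\,\omega(g).
\end{equation}
The definitions also give the following rule.
\begin{enumerate}
\item[(S)] If $x_1,\ldots,x_n$ have the same valuation $\lambda$, then $w(\sum x_i)>\lambda$ if and only if $\sum\sigma(x_i)=0$. Otherwise, $\sigma(\sum x_i)=\sum\sigma(x_i)$.
\end{enumerate}

\subsection{Division rings and determinants}
The ring $R$ need not satisfy the Ore condition. As a substitute, we use a form of the embedding theorem of Cohn and Lichtman \cite{Cohn, Lichtman}. We need it for non-discrete valuations, so we prove it in the Appendix.

\begin{pro}\label{pro:Cohn}
Let $w$ be a valuation on a ring $R$. Assume that there is $\varepsilon>0$ such that $w(aa'-a'a)\geq w(a)+w(a')+\varepsilon$ for all $a$, $a'$.
\begin{enumerate}
\item $R$ embeds in a division ring to which $w$ extends.
\item In any such division ring, the closure of the set of fractions $c^{-1}a$, with $a,c\in R$ and $c\neq 0$, is a division subring. Finitely many of its elements can be approximated arbitrarily well by fractions with a common denominator.
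\end{enumerate}
\end{pro}

Fix such an embedding for our ring $R$, and let $D$ be the closure of the fractions. By \eqref{eq:almost-commutative}, the quotient of $D^\times$ by the normal subgroup $\{x\,;\ w(x-1)>0\}$ is commutative, and it is the group of fractions of the image of $R\setminus\{0\}$. So $\sigma$ extends to a homomorphism $D^\times\to\kappa(X)^\times$. Taking common denominators, one sees that Rule (S) holds in $D$.

The rank of a matrix over $D$ is the dimension of the left span of its rows. It is also the largest size of an invertible submatrix, and it does not change when the division ring is enlarged. The Dieudonn\'e determinant is a homomorphism from $\GL_n(D)$ to the abelianization of $D^\times$; on a triangular matrix, it is the product of the diagonal entries. Thus $w(\det A)$ and $\sigma(\det A)$ are well defined.

For a non-zero row $\rho\in D^n$, let $w(\rho)$ be the least valuation of its entries. Let $\sigma(\rho)\in\kappa(X)^n$ be obtained by replacing the entries of valuation $w(\rho)$ by their symbols, and the other ones by $0$.

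\begin{lem}\label{lem:det}
Let $A$ be an $n\times n$ matrix over $D$, with rows $\rho_1,\ldots,\rho_n$.
\begin{enumerate}
\item If $A$ is invertible and $w(A_{ij})\geq x_i-y_j$ for some real numbers $x_i$, $y_j$, then $w(\det A)\geq\sum x_i-\sum y_j$. In particular, $w(\det A)\geq\sum w(\rho_i)$.
\item If the $\sigma(\rho_i)$ are linearly independent, then $A$ is invertible, $w(\det A)=\sum w(\rho_i)$, and $\sigma(\det A)=\det(\sigma(\rho_1),\ldots,\sigma(\rho_n))$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), pick an entry that minimizes $w(A_{ij})-x_i+y_j$ and clear its column by row operations. The inequalities are preserved, and we conclude by induction on $n$. For (2), divide each row on the left by one of its entries of least valuation. The new matrix has entries in the local ring $\{w\geq 0\}$, whose residue field embeds in $\kappa(X)$ through $\sigma$, and its reduction is invertible. So it is a product of elementary matrices and invertible diagonal matrices over this local ring. The two formulas follow.
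\end{proof}

\subsection{Restriction to open subgroups}\label{par:restriction}
Let $R_m\subset R$ be the ring $\F_p[[G_m]]$ in case (i), and $\OO[[G_m]][1/p]$ in case (ii). The elements $g^\alpha$, $0\leq\alpha_i<q_i$, form a basis of $R$ as a left $R_m$-module. The $b^\alpha$ with the same indices form another one, since they have the same integral span.

Let $A$ be a $k\times l$ matrix over $\F_p[[G]]$ or $\OO[[G]]$. In the basis $(g^\alpha)$, right multiplication by $A$ is given by a $kN_m\times lN_m$ matrix $A_m$ over $R_m$; we view it as a matrix over $R$. Applying the augmentation to its entries, we get a matrix $\bar A_m$ over $\F_p$ or $\OO$. This is the matrix of $A$ in the regular representation of $G/G_m$. The augmentation ideal of $\F_p[[G_m]]$ or $\OO[[G_m]]$ is the closed span of the $h-1$ with $h\in G_m$, so \eqref{eq:almost-commutative} gives
\begin{equation}\label{eq:close}
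w\big((A_m-\bar A_m)_{ij}\big)\geq sm \qquad (\forall\, i,j).
\end{equation}

\begin{pro}\label{pro:restriction}
Assume that we are in case {\rm (i)}, or in case {\rm (ii)} with $s$ small enough in terms of $m$. Then $\rank_D(A_m)=N_m\rank_D(A)$. If $A$ is invertible over $D$, then $w(\det A_m)=N_m\,w(\det A)$.
\end{pro}

\begin{proof}
The element $h_i-1=(1+b_i)^{q_i}-1$ has symbol $X_i^{q_i}$. This is clear in case (i). In case (ii), it holds as soon as $sq_i\omega_i<1$ for the finitely many $i$ with $q_i>1$. An element of $R_m$ is a series in the ordered monomials $(h-1)^\beta$. The valuations of its terms go to infinity, and their symbols are multiples of pairwise distinct monomials. So its symbol is a polynomial in the $X_i^{q_i}$.

Let $E\subset D$ be the closure of the fractions of $R_m$; it is a division ring by Proposition~\ref{pro:Cohn}. Its symbols are in the field $\kappa(X_1^{q_1},X_2^{q_2},\ldots)$, over which the monomials $X^\alpha$, $0\leq\alpha_i<q_i$, are linearly independent. By Rule (S),
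\begin{equation}\label{eq:orthogonal}
w\Big(\sum_{0\leq\alpha_i<q_i}x_\alpha b^\alpha\Big)=\min_\alpha\,(w(x_\alpha)+w(b^\alpha)) \qquad (\forall\, x_\alpha\in E).
\end{equation}
Thus $B=\sum Eb^\alpha=\sum Eg^\alpha$ has dimension $N_m$ over $E$, and it contains $R$. Conjugation by $G$ preserves $w$ and $R_m$, hence $E$. So $B$ is a subring of $D$, and it is a division ring because its dimension is finite. The matrix $A_m$ represents $A\colon B^k\to B^l$, viewed as an $E$-linear map. This proves the first formula.

Both sides of the second formula extend to homomorphisms $\GL_k(B)\to\R$. They vanish on elementary matrices and do not depend on the $E$-basis of $B$. So it suffices to consider right multiplication by one element $x\in B^\times$. By \eqref{eq:orthogonal}, its matrix $M$ in the basis $(b^\alpha)$ satisfies $w(M_{\alpha\beta})\geq w(x)+w(b^\alpha)-w(b^\beta)$. Lemma~\ref{lem:det} gives $w(\det M)\geq N_m w(x)$. The same inequality for $x^{-1}$ yields the equality.
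\end{proof}

\subsection{Proof of Theorem A}
We are in case (i). Set $r=\rank_D(A)$. If a square submatrix of $\bar A_m$ is invertible, so is the corresponding submatrix of $A_m$, by \eqref{eq:close} and Lemma~\ref{lem:det}. Hence $\rank(\bar A_m)\leq\rank_D(A_m)=rN_m$.

Conversely, let $A'$ be an $r\times r$ submatrix of $A$ which is invertible over $D$, and let $\delta$ be the corank of $\bar A'_m$. After row operations over $\F_p$, the matrix $A'_m$ has $\delta$ rows of valuation $\geq m$, and its other rows have valuation $\geq 0$. So $\delta m\leq w(\det A'_m)=N_m w(\det A')$. Altogether,
\begin{equation}
r-\frac{w(\det A')}{m}\leq\frac{\rank(\bar A_m)}{N_m}\leq r,
\end{equation}
and $\rk_G(A)=r$.

\section{Complex coefficients}\label{par:complex}

\begin{thmB}
Let $\Gamma$ be a $p$-valued group, for some prime $p$. Then $\rk_\Gamma(A)$ is an integer for every matrix $A$ over $\C[\Gamma]$.
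\end{thmB}

The preceding proof does not work in characteristic $0$. Proposition~\ref{pro:restriction} requires $s$ to be of size $p^{-m}$, while \eqref{eq:close} is useful only if $sm$ is large. We have to compare different values of $s$. In finite rank, the field of fractions of $R$ shows that ranks do not depend on $s$; in general, we shall deduce it from a concavity property.

In this section we are in case (ii), and $D_s$ denotes the division ring associated to $v_s$.

\subsection{A three circles theorem}
For a square matrix $A$ over $R$, set $f_A(s)=v_s(\det A)$ if $A$ is invertible over $D_s$, and $f_A(s)=+\infty$ otherwise.

\begin{pro}\label{pro:three-circles}
Let $A$ be a square matrix over $\OO[[G]]$. Either $f_A$ is infinite on all of $(0,1)$, or it is finite, non-negative and concave on $(0,1)$. In the second case, it is affine on some interval $(0,s_0)$.
\end{pro}

Give the degree $\omega_i$ to the variable $X_i$. For a non-zero polynomial, let $\deg^+$ and $\deg^-$ be the largest and the smallest degrees of its monomials. These functions extend to homomorphisms on $\kappa(X)^\times$. Composing with $\sigma$, we get homomorphisms $\deg^\pm_s\colon D_s^\times\to\eta\Z$. If $a\in R$ is not zero, \eqref{eq:vs} shows that $t\mapsto v_t(a)$ is locally the minimum of finitely many affine functions, with constant terms in $v(K^\times)$. Its slope is $\deg_s^+(a)$ on the left of $s$, and $\deg_s^-(a)$ on the right. We first extend this to determinants.

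\begin{lem}\label{lem:slopes}
Let $A$ be an $n\times n$ matrix over $R$ with $f_A(s)<+\infty$. For some $u>0$, the function $f_A$ is finite and affine on $[s-u,s]$ and on $[s,s+u]$, with respective slopes $\deg_s^+(\det A)$ and $\deg_s^-(\det A)$, and with constant terms in $v(K^\times)$.
\end{lem}

\begin{proof}
We treat the right side; for the left side, replace $\deg_s^-$ by $-\deg_s^+$ in the next sentence. Call pivot of a row any non-zero entry for which the pair $(v_s,\deg_s^-)$ is minimal in the lexicographic order. For $i=1,\ldots,n$ in turn, choose a pivot of the $i$-th row and use it to clear the entries below it. After a permutation of the columns, we obtain a lower unitriangular matrix $P_0$ over $D_s$ such that $V=P_0A$ is upper triangular, and each $V_{ii}$ is a pivot of its row.

Approximate $P_0$ by $c^{-1}P$, where $P$ is lower triangular with entries in $R$ and with all diagonal entries equal to $c$. The matrix $T=PA$ has entries in $R$. If the approximation is good enough, then $T_{ij}$ has the same valuation and the same symbol as $cV_{ij}$ when $V_{ij}\neq 0$, and $v_s(T_{ij})>v_s(T_{ii})$ when $V_{ij}=0$. For $t\geq s$ close to $s$, we deduce that $v_t(T_{ij})\geq v_t(T_{ii})$ for all $i$ and $j$, with strict inequality if $j<i$. So the symbols of the rows of $T$, for the parameter $t$, form an invertible triangular matrix. By Lemma~\ref{lem:det}, $T$ and $A$ are invertible over $D_t$, and
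\[
f_A(t)=\sum_{i=1}^n\big(v_t(T_{ii})-v_t(c)\big).
\]
On the right of $s$, this function is affine, its constant term is in $v(K^\times)$, and its slope is $\sum_i\deg_s^-(V_{ii})=\deg_s^-(\det A)$.
\end{proof}

The symbol of $\det A$ is a priori a rational function, so the two slopes could be in either order. The next lemma is an analogue of the theorem of Sato and Kashiwara on the regularity of determinants of pseudo-differential operators \cite{Sato-Kashiwara}, and we follow their idea of a Euclidean algorithm on symbols. See \cite{DAgnolo-Taglialatela} for Newton polygons in that setting.

\begin{lem}\label{lem:SK}
If $A$ is a square matrix over $R$ which is invertible over $D_s$, then $\deg_s^+(\det A)\geq\deg_s^-(\det A)$.
\end{lem}

\begin{proof}
If $s$ is irrational, the indices that realize the minimum in \eqref{eq:vs} all have the same weight $|\alpha|$, and $\deg_s^+=\deg_s^-$. So we assume that $s$ is rational. Then $v_s(D_s^\times)$ is discrete.

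Let $\rho_1,\ldots,\rho_n$ be the rows of $A$. Let $d_i^+$ and $d_i^-$ be the largest and the smallest degrees of the monomials that occur in $\sigma(\rho_i)$, and call $d_i^+-d_i^-$ the width of $\rho_i$. The two numbers
\[
\Delta=v_s(\det A)-\sum_i v_s(\rho_i), \qquad W=\sum_i(d_i^+-d_i^-)
\]
are non-negative and lie in fixed discrete subgroups of $\R$. We argue by induction on $(\Delta,W)$, in the lexicographic order.

If the $\sigma(\rho_i)$ are linearly independent, $\sigma(\det A)$ is a polynomial by Lemma~\ref{lem:det}, and we are done. Otherwise, let $\tau_i$ be the part of degree $d_i^+$ of $\sigma(\rho_i)$. The determinant of the $\tau_i$ vanishes, since it is the part of degree $\sum d_i^+$ of the determinant of the $\sigma(\rho_i)$. So there are a number $d$ and a non-trivial relation $\sum C_i\tau_i=0$, in which $C_i\in\kappa[X]$ is homogeneous of degree $d-d_i^+$.

Let $I$ be the set of indices with $C_i\neq0$. For $i\in I$, choose $c_i\in R$ with symbol $C_i$. Then $v_s(c_i\rho_i)$ is in $sd+v(K^\times)$; multiplying $c_i$ by a power of $\pi$, we may assume that $v_s(c_i\rho_i)=sd$. Pick $j\in I$ for which the width of $\rho_j$ is maximal, and replace $\rho_j$ by
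\[
\rho'=\sum_{i\in I}c_i\rho_i .
\]
This multiplies the determinant by $c_j$, whose symbol is homogeneous. Hence $\deg_s^+(\det A)-\deg_s^-(\det A)$ does not change.

If $v_s(\rho')>sd$, then $\Delta$ decreases. If $v_s(\rho')=sd$, then $\Delta$ is unchanged and $\sigma(\rho')=\sum C_i\sigma(\rho_i)$. All monomials of this vector have degree less than $d$ and at least $d-(d_j^+-d_j^-)$, so $W$ decreases. In both cases the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:three-circles}]
By Lemmas~\ref{lem:slopes} and~\ref{lem:SK}, the set $U=\{f_A<+\infty\}$ is open, and $f_A$ is locally concave on it. By Lemma~\ref{lem:det}, $f_A\geq0$. Assume that $U$ is not empty and let $U_0$ be one of its connected components. On $U_0$, the function $f_A$ is concave, hence bounded from above.

Suppose that $U_0$ has an endpoint $s$ in $(0,1)$. Then $A$ is singular over $D_s$, and there is a relation $\rho_j+\sum_{i\neq j}x_i\rho_i=0$ between its rows, with $x_i\in D_s$. Fix $M>0$. Approximating the $x_i$ by fractions $c^{-1}a_i$, we get a row
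\[
\rho'=c\rho_j+\sum_{i\neq j}a_i\rho_i
\]
with entries in $R$ such that $v_s(\rho')>v_s(c)+M$. By continuity, $v_t(\rho')>v_t(c)+M$ for $t$ close to $s$. Take such a $t$ in $U_0$, replace $\rho_j$ by $\rho'$, and apply Lemma~\ref{lem:det}. The other rows have non-negative valuation, so $v_t(c)+f_A(t)\geq v_t(\rho')$, and $f_A(t)>M$. Since $M$ is arbitrary, this is a contradiction. Thus $U=(0,1)$.

For $t\in(0,1)$, let $L_t$ be the affine function that coincides with $f_A$ on the right of $t$. Since $L_t\geq f_A\geq0$ on $(0,1)$, its constant term $L_t(0)$ is a non-negative element of the discrete group $v(K^\times)$. By concavity, if $t'<t$ and $L_{t'}\neq L_t$, then $L_{t'}(0)<L_t(0)$. So $L_t$ does not depend on $t$ when $t$ is small.
\end{proof}

Applying the proposition to all square submatrices, we get:

\begin{cor}\label{cor:constant-rank}
The rank over $D_s$ of a matrix with entries in $\OO[[G]]$ does not depend on $s\in(0,1)$.
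\end{cor}

\subsection{Proof of Theorem B}
We use two known results on a finitely generated, residually finite group $\Gamma$.
\begin{itemize}
\item Let $(\Gamma_m)$ be a decreasing chain of normal subgroups of finite index with trivial intersection, and let $A$ be a matrix over $\overline\Q[\Gamma]$. The rank of $A$ in the regular representation of $\Gamma/\Gamma_m$, divided by $[\Gamma:\Gamma_m]$, converges to $\rk_\Gamma(A)$. This is L\"uck's approximation theorem \cite{Luck:approx}, as extended in \cite{DLMSY}.
\item If $\Gamma$ satisfies the strong Atiyah conjecture for matrices over $\overline\Q[\Gamma]$, it satisfies it for matrices over $\C[\Gamma]$. This is proved in \cite{Jaikin:base} for all sofic groups.
\end{itemize}

\subsubsection{Reduction}
We may assume that $\Gamma$ is finitely generated. The quotients $\Gamma/\{\omega\geq\lambda\}$ are finitely generated, nilpotent, and of exponent a power of $p$; hence they are finite. Their inverse limit $G$ is a finitely generated $p$-valued pro-$p$ group in which $\Gamma$ is dense. We normalize $\omega$ as in \S~\ref{par:bases} and set $\Gamma_m=\Gamma\cap G_m$, so that $\Gamma/\Gamma_m=G/G_m$.

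By the second result above, we may assume that the coefficients of the $k\times l$ matrix $A$ lie in a number field $L$. Clearing denominators, we assume that they are algebraic integers. Let $K$ be the completion of $L$ at a place above $p$, and let $r$ be the rank of $A$ over the rings $D_s$. We shall prove that
\begin{equation}\label{eq:goal}
\left|\frac{\rank(\bar A_m)}{N_m}-r\right|\leq\frac{C}{m}
\end{equation}
for some $C>0$ and all $m\geq1$. By the first result above, this gives $\rk_\Gamma(A)=r$.

\subsubsection{The upper bound}
By Proposition~\ref{pro:restriction}, $A_m$ has rank $rN_m$ over $D_s$ when $s$ is small. By Corollary~\ref{cor:constant-rank}, it has the same rank over $D_{1/2}$.

Set $n=\rank(\bar A_m)$. Let $e_1,\ldots,e_n$ be the non-zero elementary divisors of $\bar A_m$ over $\OO$, and let $n'$ be the number of those with $v(e_i)<m/2$. Multiply $A_m$ on both sides by the invertible matrices over $\OO$ that put $\bar A_m$ in diagonal form, and consider the square block that corresponds to these $n'$ divisors. By \eqref{eq:close} with $s=1/2$, the symbols of its rows form an invertible diagonal matrix. So this block is invertible over $D_{1/2}$, and $n'\leq rN_m$.

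To bound $n-n'$ we use an archimedean estimate on determinants, as in \cite{Luck:approx}; a related comparison of ranks through congruences is made in \cite{Boschheidgen-Jaikin}. There is a constant $C_0\geq1$, independent of $m$, that bounds the $\ell^1$-norm of every row of $\bar A_m$ in every complex embedding of $L$. Let $\theta$ be a non-zero $n\times n$ minor of $\bar A_m$. It is an algebraic integer, and its conjugates have modulus at most $C_0^{kN_m}$. Therefore
\[
(n-n')\frac m2\leq\sum_i v(e_i)\leq v(\theta)\leq\log_p|{\mathrm{Norm}}_{L/\Q}(\theta)|\leq[L:\Q]\,kN_m\log_pC_0 .
\]
This gives the upper bound in \eqref{eq:goal}.

\subsubsection{The lower bound}
Let $A'$ be an $r\times r$ submatrix of $A$ which is invertible over the $D_s$. By Proposition~\ref{pro:three-circles}, there are real numbers $\mu$ and $\lambda$ such that $f_{A'}(s)=\mu+\lambda s$ for $s$ small. By Proposition~\ref{pro:restriction},
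\[
f_{A'_m}(s)=N_m(\mu+\lambda s)
\]
on some interval $(0,s_m)$. The function $f_{A'_m}$ is concave on $(0,1)$, so it stays below this affine function.

Let $\delta$ be the corank of $\bar A'_m$. After left multiplication by an invertible matrix over $\OO$, the matrix $A'_m$ has $\delta$ rows with $v_{1/2}\geq m/2$, and its other rows satisfy $v_{1/2}\geq0$. By Lemma~\ref{lem:det},
\[
\delta\,\frac m2\leq f_{A'_m}(1/2)\leq N_m\Big(\mu+\frac\lambda2\Big).
\]
Since $\rank(\bar A_m)\geq rN_m-\delta$, this completes the proof of \eqref{eq:goal} and of Theorem~B.

\subsection{Congruence subgroups}

\begin{cor}\label{cor:congruence}
Let $M$ be an abelian group without $p$-torsion such that $\bigcap_n p^nM=0$. Let $\Gamma$ be a group of automorphisms of $M$ which acts trivially on $M/pM$, or on $M/4M$ if $p=2$. Then $\Gamma$ is $p$-valued and satisfies the strong Atiyah conjecture.
\end{cor}

\begin{proof}
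For $g\neq1$, let $\omega(g)$ be the largest $n$ such that $(g-1)M\subset p^nM$. Then $g=1+p^nu$ for an endomorphism $u$ with $uM\not\subset pM$. The two inequalities in \eqref{eq:p-valuation} are immediate. The binomial formula gives $g^p=1+p^{n+1}(u+pu')$ for some endomorphism $u'$, so $\omega(g^p)=n+1$.
\end{proof}

For $p$ odd, this applies to the kernel of $\GL_n(S)\to\GL_n(S/pS)$ for every ring $S$, commutative or not, which is $p$-adically separated and has no $p$-torsion.

\begin{rem}
The absence of zero divisors in the group algebra of a $p$-valued group, in characteristic $0$, already follows from Lazard's valuations. The new point in Theorem~B is the integrality of von Neumann ranks.
\end{rem}

\section{Automorphisms of algebraic varieties}\label{par:varieties}

We now apply Theorem~B to non-linear actions. A variety over a field $\bfk$ is a reduced and separated scheme of finite type. We say that a group $\Gamma\subset\Aut(X)$ is {\bf defined over a finitely generated ring} if $X$ and the action of $\Gamma$ come, by base change, from a scheme $\XX$ of finite type over a finitely generated subring $S\subset\bfk$. Every finitely generated group of automorphisms has this property.

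\begin{thmC}
Let $X$ be a variety over a field $\bfk$ of characteristic $0$. Let $\Gamma$ be a subgroup of $\Aut(X)$ which is finitely generated or, more generally, defined over a finitely generated ring. Then $\Gamma$ has a torsion free subgroup $\Gamma_0$ of finite index that satisfies the strong Atiyah conjecture. In particular,
\[
\rk_\Gamma(A)\in\frac{1}{[\Gamma:\Gamma_0]}\,\Z
\]
for every matrix $A$ over $\C[\Gamma]$.
\end{thmC}

\subsection{Proof of Theorem C}\label{par:polydisk}
We construct an invariant $p$-adic polydisk. This technique comes from Bass and Lubotzky \cite{Bass-Lubotzky} and from Bell \cite{Bell}; we use it in the form given by Cantat and Xie (see \cite{Cantat-Xie:Acta}, and \cite{Cantat-Xie:degrees}, \S~2.2).

We may assume that $\bfk$ is algebraically closed. After passing to a subgroup of finite index and enlarging $S$, each irreducible component of $X$ is invariant and has an invariant model over $S$, namely its closure in $\XX$. The action on the product of the components is faithful. So we may assume that $X$ is irreducible, of some dimension $d$.

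Enlarging $S$ again, we find a section $z\in\XX(S)$ along which $\XX$ is smooth over $S$. A finitely generated domain of characteristic $0$ embeds in $\Z_p$ for infinitely many primes $p$ (see \cite{Lech}, and \cite{Bell}, Lemma~3.1). We fix such an embedding with $p$ odd and extend scalars to $\Z_p$. The generic fiber of $\XX$ is geometrically integral, and $\Gamma$ acts faithfully on it.

Let $\bar z\in\XX(\F_p)$ be the reduction of $z$. The completed local ring at $\bar z$ is $\Z_p[[x_1,\ldots,x_d]]$, for coordinates $x_i$ that vanish on $z$. The group $\Gamma$ permutes the finite set $\XX(\Z/p^2\Z)$. Let $\Gamma_0$ be the subgroup of elements that fix $z$ modulo $p^2$ and act trivially on the tangent space of the special fiber at $\bar z$. Its index is finite. Each $g\in\Gamma_0$ is given by power series with coefficients in $\Z_p$,
\[
g(x)=a+Bx+(\text{terms of degree}\geq2),
\]
with $a\equiv0$ modulo $p^2$ and $B\equiv{\mathrm{Id}}$ modulo $p$.

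Let $M=\Z_p\langle y_1,\ldots,y_d\rangle$ be the ring of power series whose coefficients tend to $0$. The coordinates of $\tilde g(y)=p^{-1}g(py)$ are in $M$, and $\tilde g(y)\equiv y$ modulo $p$. Thus $\varphi\mapsto\varphi\circ\tilde g^{-1}$ is an action of $\Gamma_0$ on $M$ which is trivial on $M/pM$. If $\tilde g$ is the identity, $g$ fixes pointwise a neighborhood of the smooth point $z$ in $\XX(\Q_p)$. This neighborhood is Zariski dense in the generic fiber, so $g=1$. Hence the action is faithful, and Corollary~\ref{cor:congruence} applies to $\Gamma_0$.

The last assertion holds because restriction to $\Gamma_0$ multiplies von Neumann dimensions by $[\Gamma:\Gamma_0]$ (see \cite{Luck:book}, Theorem~6.54).

\subsection{Two consequences}

\begin{cor}\label{cor:aut-linear}
Let $H$ be a finitely generated subgroup of $\GL_n(\bfk)$, where $\bfk$ has characteristic $0$. Then $\Aut(H)$ has a torsion free subgroup of finite index that satisfies the strong Atiyah conjecture.
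\end{cor}

\begin{proof}
The homomorphisms from $H$ to $\GL_n$ form an affine scheme of finite type over $\Z$, and $\Aut(H)$ acts on the underlying reduced scheme. The inclusion of $H$ in $\GL_n(\bfk)$ is a $\bfk$-point with trivial stabilizer. So Theorem~C applies.
\end{proof}

Theorem~C does not give the strong conjecture for $\Gamma$ itself, but the denominators can be made explicit. Let $\nu(d)$ be the least common multiple of the orders of the finite subgroups of $\GL_d(\Z)$.

\begin{cor}
Let $\Gamma=\Aut(\bbA^d_\Z)$ be the automorphism group of the affine space over $\Z$. Then $2^{\lfloor d/2\rfloor}\nu(d)\rk_\Gamma(A)$ is an integer for every matrix $A$ over $\C[\Gamma]$.
\end{cor}

Since $\Gamma$ contains $\GL_d(\Z)$, this is the strong conjecture up to the factor $2^{\lfloor d/2\rfloor}$.

\begin{proof}
In \S~\ref{par:polydisk} we can take $z=0$ and any odd prime $p$. The index of $\Gamma_0$ divides $n_p=p^{2d}|\GL_d(\F_p)|$, so the greatest common divisor of the $n_p$ is a common denominator. We now use Minkowski's computation of $\nu(d)$ (see \cite{Serre}, \S~1). If $\ell$ is an odd prime and $p$ generates $(\Z/\ell^2\Z)^\times$, then $\ell$ has the same exponent in $n_p$ and in $\nu(d)$. The exponent of $2$ is $d+v_2(d!)$ in $\nu(d)$, and $d+v_2(d!)+\lfloor d/2\rfloor$ in $n_3$.
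\end{proof}

\subsection{An example}\label{par:example}
Let $\Gamma\subset\Aut(\bbA^3_\C)$ be generated by $\GL_3(\Z)\ltimes\Z^3$ and $(x,y,z)\mapsto(x+z^2,y,z)$. Let $\Gamma'$ be a subgroup of finite index, and choose $n\geq1$ such that $g^n\in\Gamma'$ for all $g\in\Gamma$. We claim that {\sl the translation $(x+n,y,z)$ is in the kernel of every homomorphism from $\Gamma'$ to a torsion free linear group in characteristic $0$.}

If $\Gamma$ contains $(x,y,z+ay^j)$, two successive commutators of $(x+z^2,y,z)$ with this map give $(x\pm2a^2y^{2j},y,z)$. Permuting the coordinates and iterating, we see that $\Gamma'$ contains maps $(x+ay^j,y,z)$ with $a\in\Z\setminus\{0\}$ and $j$ arbitrarily large. Such a map and $(x,y+n,z)$ generate a nilpotent group, in which a commutator of length $j+1$ is a translation $(x+c,y,z)$ with $c\in\Z\setminus\{0\}$. On the other hand, the class of a torsion free nilpotent subgroup of $\GL_N$ is at most $N$: it does not change on passing to a subgroup of finite index, and a connected nilpotent linear algebraic group is the product of a torus and a unipotent group. So some translation $(x+c,y,z)$ is in the kernel, and the claim follows because the image is torsion free.

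Compact $p$-adic analytic groups are linear over $\Q_p$. Thus no subgroup of finite index in $\Gamma$ is residually torsion free compact $p$-adic analytic, and the method of \cite{Farkas-Linnell, Fisher-Ng} does not apply. Moreover, $\Gamma'$ contains a subgroup of finite index of $\SL_3(\Z)$, so it is neither locally indicable nor a subgroup of a hyperbolic group.

\section{Appendix: Proof of Proposition~\ref{pro:Cohn}}

Let $a$ and $c\neq0$ be elements of $R$, and set $\ad_c(a)=ca-ac$. Then $\ad_c^n(a)=c^na-d_nc$, where $d_n$ is a non-commutative polynomial in $a$ and $c$ with integer coefficients. The hypothesis gives
\begin{equation}\label{eq:approx-Ore}
w(c^na-d_nc)\geq nw(c)+w(a)+n\varepsilon .
\end{equation}

We prove (1). Let $R'$ be the ring of finite sums $\sum a_xT^x$, with $x\in\R$ and $a_x\in R$, where the $T^x$ are central and $T^xT^y=T^{x+y}$. Set $w(\sum a_xT^x)=\min(w(a_x)+x)$. This is a valuation, as one sees by considering in each factor the largest exponent that realizes the minimum. It satisfies the same hypothesis, so \eqref{eq:approx-Ore} holds in $R'$.

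For $M>0$, consider the quotient ring $R'_M=\{w\geq0\}/\{w\geq M\}$. The classes of the elements of valuation $0$ form a multiplicative set without zero divisors. By \eqref{eq:approx-Ore}, it satisfies the left Ore condition. Let $O_M$ be the corresponding ring of left fractions. Every non-zero element of $O_M$ is a unit times $T^x$, for a unique $x\in[0,M)$. The annihilator of $T^x$ is $T^{M-x}O_M$, and $O_M/T^{M'}O_M=O_{M'}$ for $0<M'\leq M$.

Consequently, in the inverse limit $O$ of the $O_M$, the elements $T^x$ are not zero divisors, and every non-zero element can be written uniquely as $T^xu$ with $x\geq0$ and $u$ a unit. Inverting the $T^x$, we obtain a division ring that contains $R'$. The formula $w(T^xu)=x$ extends the valuation.

We prove (2). By \eqref{eq:approx-Ore}, $ac^{-1}$ is the limit of the fractions $c^{-n}d_n$. Apply this to $a_1c_2^{-1}$ and to $c_1c_2^{-1}$ in the expressions
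\[
(c_1^{-1}a_1)(c_2^{-1}a_2) \quad\text{and}\quad c_1^{-1}a_1+c_2^{-1}a_2=c_1^{-1}(a_1+c_1c_2^{-1}a_2).
\]
We see that products and sums of fractions are limits of fractions. The inverse of a non-zero fraction is a fraction. Since the operations are continuous, the closure of the set of fractions is a division ring.

Finally, suppose that $x_1,\ldots,x_{n-1}$ are approximated by fractions $c^{-1}a_i$. Approximate $cx_n$ by a fraction $c'^{-1}a'$. Then $(c'c)^{-1}a'$ approximates $x_n$, and $c^{-1}a_i=(c'c)^{-1}c'a_i$. The existence of common denominators follows by induction on $n$.

\end{document}
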